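\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gl}{Gl}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Coclass Families, Rank and Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Eick and Green that the mod-$p$ cohomology ring is constant on a coclass family. The method gives a structural form of Symonds' finiteness theorem: the cohomology of a $p$-group of rank $r$, with its Steenrod operations, is determined by a bounded amount of group-theoretic data. We deduce that at most $p^{O(r^5\log^4r)}$ different rings occur.
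\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Eick and Green conjectured in \cite[Conjecture~3]{EG1} that all but finitely many of the groups in a coclass family have the same mod-$p$ cohomology ring, and they proved the corresponding statement for Quillen categories. Here we prove their conjecture. It turns out that no groups need be excluded and that the Steenrod operations are preserved as well.

\begin{theorem}
\label{th:family}
All the groups in a coclass family have isomorphic mod-$p$ cohomology, as graded algebras over the Steenrod algebra.
\end{theorem}

Coclass families were introduced by Eick and Leedham-Green \cite{ELG}. Such a family consists of extensions $G_j$ of a fixed $p$-group $P$ by the quotients $T/p^jT$ of a fixed lattice $T$; the definition is recalled in Section~\ref{sec:family}. As in \cite{EG1}, the family starts at $p^j=|P|^3$. Some lower limit is needed, as the quaternion group of order 8 shows.

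The closest earlier result is due to Symonds \cite[1.1]{S1}: the $p$-groups of rank $r$ have only finitely many cohomology rings. (A group has rank at most $r$ if each of its subgroups has a generating set of size at most $r$.) This settled Carlson's conjecture on groups of fixed coclass, previously known for $p=2$ \cite{Ca,DGG}, and Symonds later extended it to profinite groups and fusion systems \cite{S2}. It leaves finitely many possible rings for each family. As Symonds points out, his proof does not say which groups have the same cohomology, because it proceeds by counting presentations. Additive isomorphisms for quotients of uniserial space groups with cyclic point group were found by Garaialde Oca\~na \cite{Ga}, and there is computational evidence for the conjecture in \cite{EK}.

Our main tool is a criterion for two groups to have the same cohomology. It cannot involve only quotients of bounded order, since the dihedral and quaternion groups of order $2^n$ agree modulo their centres. Instead, for a power $q$ of $p$, we write $G=\Gamma/A$, where $A$ is a free $\Z/q$-module that is central in a suitable normal subgroup $U$ of $\Gamma$. We call the crossed module $A\to\Gamma/U^q$, together with the subgroup $U/U^q$, a \emph{$q$-shadow} of $G$ (Definition~\ref{de:shadow}). We show that it determines the cohomology of $G$ in degrees less than $q$. This leads to the following strengthening of \cite[1.1]{S1}. Throughout the paper,
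\[ m=r(\lceil\log_2r\rceil+4). \]

\begin{theorem}
\label{th:main}
Let $q\geq p^{m+2}$ be a power of $p$. Every finite $p$-group of rank at most $r$ has a $q$-shadow of size bounded in terms of $q$ and $r$. If two such groups have a $q$-shadow in common then their cohomology rings are isomorphic over the Steenrod algebra.
\end{theorem}

The presentations counted in \cite{S1} extend to a degree that is a large power of $p$, so the resulting bound on the number of rings is doubly exponential in $r$ and is not polynomial in $p$. There are far fewer shadows.

\begin{theorem}
\label{th:count}
Let $\nu(p,r)$ be the number of isomorphism classes of cohomology rings of finite $p$-groups of rank at most $r$, counted either with or without their Steenrod operations. There is an absolute constant $c$ such that, for all $p$ and all $r\geq2$,
\[ p^{\frac2{27}r^3-cr^2}\leq\nu(p,r)\leq p^{cr^5(\log r)^4}. \]
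\end{theorem}

Thus $\log_p\nu(p,r)$ grows polynomially in $r$, uniformly in $p$. We have not determined the exact rate of growth.

The criterion is not confined to $p$-groups.

\begin{theorem}
\label{th:cong}
Let $G$ be a compact $p$-adic analytic group and $V$ a uniform open normal subgroup of index $f$ and dimension $d\geq1$. The rings $H^*(G/V^{p^n};\F)$ with $p^n\geq(2p^2(d+1)f^2)^2$ are all isomorphic over the Steenrod algebra. In particular, $H^*(\Gl_a(\Z/p^n);\F)$ is independent of $n$ for $n\geq10a^2+6$.
\end{theorem}

For $a=2$ and $p$ odd, Meyer \cite{Me} showed that the $E_2$-page of a spectral sequence for the Sylow subgroup is independent of $n$.

Finally, infinite groups can be included.

\begin{corollary}
\label{cor:prop}
Theorems~\ref{th:main} and~\ref{th:count} remain true for the class of all pro-$p$ groups of rank at most $r$, with continuous cohomology.
\end{corollary}

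We make no claim about the number of rings for the more general profinite groups of \cite{S2}.

We rely on two theorems of Symonds: the existence of a powerful $\Omega$-extendible subgroup of bounded index \cite{S1} and the Regularity Theorem \cite{S3}. The new ingredients are the comparison theorem of Section~\ref{sec:shadow} and the constructions of shadows that follow it.

\section{Powerful Groups}
\label{sec:power}

The prime $p$ is fixed and $q=p^k$ always has $k\geq2$. Coefficients are in $\F$ when they are not shown. Groups are profinite, possibly finite; subgroups are closed and cochains are continuous. We write $G^{p^i}$ for the subgroup generated by the $p^i$th powers and $\Omega_1(G)$ for the one generated by the elements of order $p$.

A finitely generated pro-$p$ group $N$ is powerful if $N/N^p$ is abelian ($N/N^4$ when $p=2$). We use the following properties of such a group freely \cite[Chapters~1--4]{DDMS}. Its rank equals its minimal number of generators. The subgroup $N^{p^i}$ is powerful, has Frattini subgroup $N^{p^{i+1}}$ and is generated by the $p^i$th powers of any set of generators of $N$. Moreover
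\[ (N^{p^i})^{p^j}=N^{p^{i+j}},\qquad [N^{p^i},N^{p^j}]\leq N^{p^{i+j+1}}, \]
and $N^{p^i}$ is uniform, hence torsion free, for large $i$.

For an elementary abelian group $W$, let $B(W)\leq H^2(W)$ be the image of the Bockstein; it is naturally the dual of $W$. We call a pro-$p$ group $U$ of finite rank \emph{$\Omega$-extendible} if $W=\Omega_1(U)$ is central and $B(W)$ lies in the image of restriction from $H^2(U)$. For finite groups this is equivalent to the usual definition, by \cite[3.3]{S1}. Finite abelian $p$-groups have the property, and it passes to subgroups and direct products.

One way to verify the second condition is to exhibit a central extension $E\to\hat U\to U$ in which the preimage $\hat W$ of $W$ is a free $\Z/p^2$-module and $E=\Omega_1(\hat W)$. The components of the extension class then restrict to a basis of $B(W)$.

\begin{theorem}
\label{th:known}
Let $G$ be a finite $p$-group.
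\begin{enumerate}
\item If $G$ is powerful and $\Omega$-extendible then $H^*(G)$ is isomorphic to the cohomology ring of a finite abelian $p$-group.
\item If $G$ has rank at most $r$ then it has a powerful $\Omega$-extendible normal subgroup of index at most $p^{m-r}$.
\item If $G$ has rank at most $r$ then $\dim H^i(G)\leq m^i$. Hence $|H^i(G;M)|\leq|M|^{m^i}$ for every $G$-module $M$ of $p$-power order.
\end{enumerate}
\end{theorem}

Part (1) is due to Weigel \cite{We} and to Minh and Symonds \cite{MS}; see \cite[3.4]{S1}. Parts (2) and (3) follow from \cite[4.1]{S1} and \cite[1.2]{S1}.

\begin{lemma}
\label{le:structure}
Let $U$ be $\Omega$-extendible, and suppose that $U/U^q$ is abelian and that $W=\Omega_1(U)$ lies in $U^{q/p}$. Then $U/U^q$ is a free $\Z/q$-module and
\[ H^*(U)=\Lambda(H^1(U))\otimes\F[y_1,\ldots,y_e] \]
for any $y_i\in H^2(U)$ that restrict to a basis of $B(W)$. In particular, restriction induces an isomorphism $H^2(U)/\Lambda^2(H^1(U))\cong B(W)$.
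\end{lemma}

\begin{proof}
We treat finite $U$ here and infinite $U$ in Section~\ref{sec:further}. The group $U$ is powerful, so by Theorem~\ref{th:known}(1) its number of generators is the Krull dimension of $H^*(U)$. By Quillen \cite{Qu}, this is the rank $e$ of $W$. The powerful group $U^{q/p}$ contains $W$, so $|U^{q/p}:U^q|\geq p^e$. This forces $U/U^q\cong(\Z/q)^e$.

When $p=2$ it follows that every class of degree 1 lifts to $\Z/4$ and so has square zero. Thus, for every $p$, the ring $H^*(U)$ is exterior on $e$ classes of degree 1 tensored with polynomial on $e$ classes of degree 2. Now $H^1(U)$ restricts to zero on $W$, so restriction factors through the $e$-dimensional space $H^2(U)/\Lambda^2(H^1(U))$. The image contains $B(W)$, which also has dimension $e$, and the lemma follows.
\end{proof}

\section{Degree Bounds}
\label{sec:degree}

Say that a connected graded algebra is \emph{$L$-bounded} if it has a presentation as an associative algebra with generators in degrees less than $L$ and relations in degrees less than $2L$.

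Let $G$ be a finite group. By parameters for $G$ we mean finitely many homogeneous classes $x_i$ of positive degree such that $H^*(G)$ is finite over the subalgebra that they generate. Put $\Sigma=\sum(\deg x_i-1)$ and $D=\max\deg x_i$. The Regularity Theorem \cite[0.2]{S3}, together with \cite[2.1]{S4}, shows that $H^*(G)$ has a graded-commutative presentation with generators in degrees at most $\max\{\Sigma,D\}$ and relations in degrees at most $\max\{2\Sigma,\Sigma+1,D\}$. So $H^*(G)$ is $L$-bounded whenever $\sum\deg x_i<L$.

The next proof is a more economical variant of the construction in \cite[\S5]{S1}.

\begin{proposition}
\label{pr:degree}
Let $G$ be a finite group and $N$ an $\Omega$-extendible normal $p$-subgroup of index $f$, with $\Omega_1(N)$ of rank at most $r$. Then $H^*(G)$ is $2(r+1)f^2$-bounded. If $G$ is a $p$-group then it is $2(r+1)f$-bounded.
\end{proposition}

\begin{proof}
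If $K\unlhd G$ then the inflations of parameters for $G/K$, together with classes that restrict to parameters for $K$, are parameters for $G$. This is \cite[2.4]{S1}, whose proof by reduction to elementary abelian subgroups applies to any finite group. Since $W=\Omega_1(N)$ is the only maximal elementary abelian subgroup of $N$, classes that restrict to parameters for $W$ are parameters for $N$ \cite{Qu}. Choose $y_i\in H^2(N)$ restricting to a basis $\bar y_i$ of $B(W)$, and let $\mathcal N$ be the Evens norm from $N$ to $G$ \cite[Chapter~6]{Ev}.

Suppose that $G$ is a $p$-group. We can choose the basis so that $G$ acts unitriangularly. Then $\mathcal N(y_i)$ has degree $2f$ and restricts on $W$ to $\prod_{g\in G/N}g\bar y_i$, which is congruent to $\bar y_i^f$ modulo $(\bar y_1,\ldots,\bar y_{i-1})$. These restrictions are parameters for $W$. In a group of order $p^i$, the norm of a non-zero class of degree 2 on a central subgroup of order $p$ has degree $2p^{i-1}$ and restricts to a parameter for that subgroup. By induction, $G/N$ has parameters of degrees $2,2p,\ldots,2f/p$. The sum of all the degrees is less than $2(r+1)f$.

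If $G$ is not a $p$-group then $f\geq2$. For $G/N$ take the $f$ Chern classes of the regular representation. For $N$ take the components of the $\mathcal N(1+y_i)$ in degrees $2,4,\ldots,2f$. These restrict to the elementary symmetric functions in the conjugates of $\bar y_i$, over which $\bar y_i$ is integral. The degrees sum to at most $(r+1)f(f+1)<2(r+1)f^2$.
\end{proof}

Since $2(r+1)\leq p^{r+1}$, Theorem~\ref{th:known}(2) now gives the following.

\begin{corollary}
\label{cor:degree}
The cohomology ring of a finite $p$-group of rank at most $r$ is $p^{m+1}$-bounded.
\end{corollary}

\section{Shadows}
\label{sec:shadow}

\begin{definition}
\label{de:shadow}
A \emph{$q$-cover} of $G$ is an extension $1\to A\to\Gamma\to G\to1$ with $A$ finite, together with an open normal pro-$p$ subgroup $U$ of $\Gamma$, of finite rank and containing $A$, such that
\begin{enumerate}
\item $A$ is a free $\Z/q$-module, is central in $U$ and contains $\Omega_1(U)$,
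\item $U/U^q$ is abelian, and
\item $U$ is $\Omega$-extendible.
\end{enumerate}
Its \emph{shadow} consists of the finite group $\bar\Gamma=\Gamma/U^q$, the subgroup $\bar U=U/U^q$, the $\bar\Gamma$-module $A$ and the natural map $\partial\colon A\to\bar\Gamma$. We call this a $q$-shadow of $G$. A morphism of shadows is a pair of homomorphisms $\bar\Gamma\to\bar\Gamma'$ and $A\to A'$ that takes $\bar U$ into $\bar U'$ and is compatible with $\partial$ and the actions.
\end{definition}

\begin{theorem}
\label{th:compare}
A morphism from a $q$-shadow of $G$ to a $q$-shadow of $G'$ induces, functorially, linear maps $H^n(G')\to H^n(G)$ for $n<q$. These preserve products in this range. They commute with $\beta$ and the $P^i$ (the $Sq^i$ if $p=2$) on classes of degree less than $q/p$.
\end{theorem}

\begin{corollary}
\label{cor:compare}
If $G$ and $G'$ have isomorphic $q$-shadows and their cohomology rings are $(q/p)$-bounded, then these rings are isomorphic over the Steenrod algebra.
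\end{corollary}

\begin{proof}
All generators and relations lie in degrees less than $q$, so the isomorphism given by the theorem extends to the whole ring. It commutes with the Steenrod operations on the generators, hence everywhere by the Cartan formula.
\end{proof}

To prove the theorem we resolve $G$ by a simplicial group and show that the cohomology can be calculated there with polynomial cochains of low degree, which depend only on the shadow. Polynomial cochains are in the tradition of Lazard \cite{La} and Passi \cite{Pa}; the simplicial group is the usual nerve of a crossed module.

Fix a $q$-cover and put $Q=\Gamma/U$ and $W=\Omega_1(U)=\Omega_1(A)$. Let
\[ \Gamma_s=\{(g_0,\ldots,g_s) : g_i\in\Gamma,\ g_0A=\cdots=g_sA\}. \]
These groups form a simplicial group under omission and repetition of entries. Let $U_s\leq\Gamma_s$ consist of the tuples with entries in $U$, so that $\Gamma_s/U_s=Q$. Writing a tuple as $(g,a_1g,\ldots,a_sg)$ identifies $\Gamma_s$ with $A^{\times s}\rtimes\Gamma$ and $U_s$ with $A^{\times s}\times U$. Thus $U_s$ satisfies the hypotheses of Lemma~\ref{le:structure}, we have $\Omega_1(U_s)=W^{\times(s+1)}$, and $U_s^q$ is the diagonal copy of $U^q$. Set
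\[ \bar\Gamma_s=\Gamma_s/U_s^q=A^{\times s}\rtimes\bar\Gamma,\qquad \bar U_s=U_s/U_s^q=A^{\times s}\times\bar U. \]
The zeroth face map of $\bar\Gamma_\bullet$ is
\[ (a_1,\ldots,a_s;g)\mapsto(a_2a_1^{-1},\ldots,a_sa_1^{-1};\partial(a_1)g). \]
The other faces and the degeneracies omit or repeat an $a_i$ or insert a 1. So the pair of simplicial groups $\bar U_\bullet\leq\bar\Gamma_\bullet$ is a functor of the shadow.

Consider functions $\Gamma_s^{\times(t+1)}\to\F$. Let $D^{s,t}$ be the space of those that are invariant under diagonal left translation by $U_s$, and let $C^{s,t}=(D^{s,t})^Q$ be the space of those invariant under $\Gamma_s$. Both $C$ and $D$ are bicosimplicial algebras. The cohomology of $D^{s,\bullet}$ is $H^*(U_s)$, by restriction to the homogeneous cochains of $U_s$.

For fixed $t$, inhomogeneous coordinates identify $C^{\bullet,t}$ with the \v Cech complex of the surjection $\Gamma^{\times t}\to G^{\times t}$. This surjection has a continuous section, so $C^{\bullet,t}$ is a resolution of the space of $t$-cochains of $G$. Hence the total cohomology of $C$ is $H^*(G)$.

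Let $J$ be the kernel of the map of group algebras $\F[\bar\Gamma_s^{\times(t+1)}]\to\F[Q^{\times(t+1)}]$. Say that a function has \emph{weight at most $w$} if it factors through $\bar\Gamma_s^{\times(t+1)}$ and its linear extension vanishes on $J^{w+1}$. This can be tested on each coset of the abelian group $\bar U_s^{\times(t+1)}$ separately, where it says that the function is polynomial of degree at most $w$. The simplicial operators are homomorphisms that respect these subgroups, so the functions of weight at most $w$ form bicosimplicial subspaces $F_wC\subseteq C$ and $F_wD\subseteq D$. The Leibniz rule for difference operators gives $F_v\cdot F_w\subseteq F_{v+w}$. The spaces $F_wC$ and the products between them are functors of the shadow.

Write $\Lambda_s=\Lambda(H^1(U_s))\subseteq H^*(U_s)$.

\begin{lemma}
\label{le:vertical}
For $w<q$, the map $H^t(F_wD^{s,\bullet})\to H^t(U_s)$ is injective. Its image is $\Lambda^t_s$ if $t\leq w$ and is zero otherwise.
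\end{lemma}

\begin{proof}
Choose a transversal to $U_s$ in $\Gamma_s$ containing 1, and define $\pi\colon\Gamma_s\to U_s$ by $\pi(u\tau)=u$ for $\tau$ in the transversal. Restriction and composition with $\pi$ are inverse homotopy equivalences between $D^{s,\bullet}$ and the homogeneous cochains of $U_s$, by means of the standard homotopy
\[ (h\phi)(g_0,\ldots,g_t)=\sum_i(-1)^i\phi(\pi g_0,\ldots,\pi g_i,g_i,\ldots,g_t). \]
Modulo $U_s^q$, each substitution used here is, on each coset and up to right translations, a homomorphism between Cartesian powers of $\bar U_s$. None of them increases weight. So we may replace $F_wD^{s,\bullet}$ by the complex of cochains of weight at most $w$ on the abelian group $\bar U_s$.

This complex is dual to the quotient of the bar complex of $\F[\bar U_s]$ that has terms $\F[\bar U_s^{\times t}]/I^{w+1}$, where $I$ is the augmentation ideal. By Lemma~\ref{le:structure}, $\bar U_s\cong(\Z/q)^d$ with $d=\dim H^1(U_s)$, and so
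\[ \F[\bar U_s]\cong\F[z_1,\ldots,z_d]/(z_1^q,\ldots,z_d^q), \]
with the $z_i$ generating the augmentation ideal. Since $w<q$, our quotient is the part of the bar complex of the polynomial ring $\F[z_1,\ldots,z_d]$ in internal degrees at most $w$. For the polynomial ring, $\Tor_t(\F,\F)$ has dimension $\binom dt$ and lies in internal degree $t$. Hence $H^t(F_wD^{s,\bullet})$ has dimension $\binom dt$ for $t\leq w$ and vanishes for $t>w$.

A cup product of $t$ homomorphisms $\bar U_s\to\F$ has weight at most $t$. So for $t\leq w$ the image contains $\Lambda^t_s$, which also has dimension $\binom dt$.
\end{proof}

Thus the cochains of low weight miss the polynomial generators of $H^*(U_s)$. The point of using the cover is that these generators cancel in the other direction.

\begin{lemma}
\label{le:horizontal}
For each $t$, the cosimplicial vector space $H^t(U_\bullet)/\Lambda^t_\bullet$ is acyclic.
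\end{lemma}

\begin{proof}
Filter $H^*(U_s)$ by the $\Lambda_s$-submodules generated by the products of at most $j$ classes of degree 2. The filtration is natural in $s$, is finite in each degree and starts with $\Lambda_s$. By Lemma~\ref{le:structure}, its $j$th quotient is naturally $\Lambda_s\otimes S^j(W_s^*)$, where $W_s=\Omega_1(U_s)=W^{\times(s+1)}$ and $S^j$ is the symmetric power.

The simplicial vector space $W_\bullet$ is the \v Cech nerve of $W\to0$, so its identity map is simplicially homotopic to zero by a linear homotopy. Therefore $S^j(W_\bullet^*)$ is acyclic for $j>0$. By the Eilenberg--Zilber and K\"unneth theorems, so is its tensor product with any cosimplicial vector space.
\end{proof}

\begin{proposition}
\label{pr:weight}
The map $H^n(F_wC)\to H^n(C)=H^n(G)$ on total cohomology is an isomorphism for $n\leq w<q$.
\end{proposition}

\begin{proof}
Put $E=D/F_wD$. By Lemma~\ref{le:vertical}, $H^t(E^{s,\bullet})=H^t(U_s)/\Lambda^t_s$ for $t\leq w$. By Lemma~\ref{le:horizontal} and the spectral sequence of a double complex, the total complex of $E$ is exact in degrees at most $w$.

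Decomposing functions according to their support expresses $D^{s,t}$, $F_wD^{s,t}$ and $E^{s,t}$ as direct sums indexed by $Q^{\times(t+1)}$, and $Q$ permutes the summands freely. All three are therefore free, hence injective, $\F Q$-modules. It follows that $E^Q=C/F_wC$. It also follows that the total complex of $E$ is split exact over $\F Q$ in degrees at most $w$. So $C/F_wC$ has no cohomology in these degrees, and the long exact sequence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compare}]
By the Eilenberg--Zilber theorem we can replace total complexes by diagonals. The diagonal of $C$ is the cochain algebra of a simplicial profinite set that maps to the nerve of $G$, so the identification of its cohomology with $H^*(G)$ respects products and Steenrod operations. Define the required maps by
\[ H^n(G')\cong H^n(F_{q-1}C')\longrightarrow H^n(F_{q-1}C)\cong H^n(G). \]
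They are clearly functorial.

By Proposition~\ref{pr:weight}, a class of degree $n<q$ is represented by a cocycle $\phi$ of weight at most $n$. If $\psi$ is such a cocycle in degree $n'$ and $n+n'<q$, then $\phi\cup\psi$ lies in $F_{q-1}$ and its formation commutes with the morphism. So products are preserved.

Each of $\beta$, $P^i$ and $Sq^i$ is given on a cocycle $\phi$ by a universal linear combination of $p$-fold products of images of $\phi$ under cosimplicial operators \cite[\S\S7--8]{May}. The result has weight at most $pn$, and it has degree at most $pn$ unless the operation vanishes on all classes of degree $n$. So the same argument applies when $pn<q$.
\end{proof}

\section{Coclass Families}
\label{sec:family}

\begin{proposition}
\label{pr:lattice}
Let $P$ be a finite group and $T$ a $\Z_pP$-lattice. Let $\rho\in Z^2(P;T)$, $\eta\in Z^3(P;T)$ and $\sigma\in C^2(P;T)$ satisfy $\delta\sigma=p^e\eta$. For $j\geq e$, let $G_j$ be the extension of $P$ by $T/p^jT$ with cocycle $\rho+p^{j-e}\sigma$. Then the groups $G_j$ with $p^{j-e}\geq q$ have a common $q$-shadow.
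\end{proposition}

\begin{proof}
Let $R=\Z_pP\otimes T$ with the diagonal action and define $\iota\colon T\to R$ by $\iota(t)=\sum_{g\in P}g\otimes t$. This map is equivariant and is split over $\Z_p$. Since $R$ is free over $\Z_pP$, there is a cochain $\gamma\in C^2(P;R)$ with $\delta\gamma=\iota\eta$. Set
\[ L_j=(T\oplus R)/\{(p^jt,-\iota t):t\in T\}. \]
This is a lattice of the same rank as $R$, and $R$ embeds in it with quotient $T/p^jT$. The cochain $\tau_j=(\rho+p^{j-e}\sigma,-\gamma)$ has coboundary $(p^j\eta,-\iota\eta)$, so it is a cocycle with values in $L_j$.

Let $A=R/qR$ and $U_j=L_j/qR$, and let $\Gamma_j$ be the extension of $P$ by $U_j$ with cocycle $\tau_j$. Then $\Gamma_j/A=G_j$. The finite abelian groups $A\leq U_j$ have the same rank, so $A$ contains $\Omega_1(U_j)$. Thus we have a $q$-cover of $G_j$.

If $q$ divides $p^{j-e}$ then
\[ \bar U_j=L_j/qL_j=T/qT\oplus R/(qR+\iota T). \]
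The cocycle $\tau_j$ reduces to $(\rho,-\gamma)$, and $\partial$ is the natural map from $R/qR$ onto the second summand. None of this depends on $j$.
\end{proof}

We now recall the definition of a coclass family from \cite[\S\S3, 5.1]{EG1}, in the cocycle form of \cite[\S\S2--3]{EG2}. Let $S$ be an infinite pro-$p$ group of finite coclass. Take a term $T=\gamma_\ell(S)$ of the lower central series such that $T\cong\Z_p^d$ and the finite $p$-group $P=S/T$ has the same coclass as $S$. The action of $P$ on $T$ is uniserial; in particular, $\mathbb Q_p\otimes T$ is a non-trivial irreducible module. Let $\rho$ be a cocycle defining $S$ and put $f=|P|$.

Given $\eta\in Z^3(P;T)$, choose $\sigma$ with $\delta\sigma=f\eta$. The coclass family defined by $\eta$ consists of the extensions $G_j$ of $P$ by $T/p^jT$ with cocycle $\rho+(p^j/f)\sigma$, for all $j$ with $p^j\geq f^3$. The choice of $\sigma$ does not affect these extensions, because $f$ annihilates $H^2(P;T)$.

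Propositions~\ref{pr:degree} and~\ref{pr:lattice} and Corollary~\ref{cor:compare} already prove the conjecture of Eick and Green. To reach the start of the family we need to estimate the order of $\eta$.

\begin{proof}[Proof of Theorem~\ref{th:family}]
Let $K$ be the kernel of the action of $P$ on $T$. The regular representation of $P/K$ contains both $\mathbb Q_p\otimes T$ and the trivial module, so $d+1\leq|P:K|$. Choose $z\in P$ whose image in $P/K$ is central of order $p$, and let $h=|P:C_P(z)|$. The conjugates of $z$ lie in $zK$, so $h\leq|K|$ and hence $(d+1)h\leq f$.

By irreducibility, $1+z+\cdots+z^{p-1}$ acts on $T$ as zero, so $p$ acts as $z-1$ times a polynomial in $z$. Since $z$ is central in $C_P(z)$, it acts trivially on $H^*(C_P(z);T)$, which is therefore annihilated by $p$. By transfer, $p^e=ph$ annihilates $H^3(P;T)$.

Note that $p^e$ divides $f$. We can thus take $\sigma=(f/p^e)\sigma'$ with $\delta\sigma'=p^e\eta$, and then $G_j$ has cocycle $\rho+p^{j-e}\sigma'$. By Proposition~\ref{pr:lattice}, all the groups in the family have a common $q$-shadow for $q=f^3/(ph)$. Their cohomology rings are $2(d+1)f$-bounded, by Proposition~\ref{pr:degree} with $N=T/p^jT$. So Corollary~\ref{cor:compare} applies provided that $q\geq2p(d+1)f$, that is,
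\[ f^2\geq2p^2(d+1)h. \]

If $f\geq p^3$ this follows from $(d+1)h\leq f$. The group $P$ is not cyclic, since $S$ is non-abelian and $T\leq[S,S]$. So the only other case is $P\cong(\Z/p)^2$. Then $h=1$, and $P/K$ is cyclic by irreducibility, so $d+1\leq p$ and the inequality holds again.
\end{proof}

\section{Groups of Bounded Rank}
\label{sec:rank}

In this section $G$ is a pro-$p$ group of rank at most $r$, possibly finite. The first lemma iterates an idea from the proof of \cite[4.1]{S1}: an obstruction of degree 3 dies on the Frattini subgroup.

\begin{lemma}
\label{le:class}
There is a powerful normal subgroup $N$ of $G$, of index at most $p^m$, and a class $z\in H^2(N^q;(\Z/pq)^r)$ whose reduction modulo $p$ is non-zero on every subgroup of order $p$ of $N^q$.
\end{lemma}

\begin{proof}
Suppose that $G$ is finite, and take $N$ from Theorem~\ref{th:known}(2). Choose $z_0\in H^2(N;(\Z/p)^r)$ whose components restrict to a spanning set of $B(\Omega_1(N))$; it is non-zero on every subgroup of order $p$.

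Given $z_i\in H^2(N^{p^i};(\Z/p^{i+1})^r)$, the obstruction to lifting its coefficients to $(\Z/p^{i+2})^r$ lies in $H^3(N^{p^i})^r$. The group $N^{p^i}$ is powerful and $\Omega$-extendible, so its cohomology satisfies $H^3=H^1\cdot H^2$, by Theorem~\ref{th:known}(1). Hence the obstruction vanishes on the Frattini subgroup $N^{p^{i+1}}$, and we let $z_{i+1}$ be a lift there. Take $z=z_k$.

If $G$ is infinite, it has an open normal uniform subgroup \cite[4.3]{DDMS}. So it has a torsion-free open normal subgroup $Z$ that lies in $H^q$ for each of the finitely many subgroups $H$ of index at most $p^m$. Apply the finite case to $G/Z$, and let $N$ be the preimage of the resulting subgroup. Since $Z\leq N^q$, the group $N$ is powerful and we can inflate the class to $N^q$. Every subgroup of order $p$ embeds in $G/Z$, so the inflation has the required property.
\end{proof}

Let $\hat A$ be the $G$-module coinduced from the trivial $N^q$-module $(\Z/pq)^r$. By Shapiro's Lemma, $z$ corresponds to a class in $H^2(G;\hat A)$, hence to an extension $\hat\Gamma$ of $G$ by $\hat A$. Put
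\[ A=\hat A/\hat A^q,\qquad \Gamma=\hat\Gamma/\hat A^q, \]
and let $U\leq V$ be the preimages in $\Gamma$ of $N^{q^2}\leq N^q$.

\begin{proposition}
\label{pr:cover}
The groups $A\leq U\leq\Gamma$ form a $q$-cover of $G$. In its shadow, $\partial$ has cokernel $G/N^{q^3}$ and kernel of rank at most $r$.
\end{proposition}

\begin{proof}
The normal subgroup $N^q$ acts trivially on $\hat A$, so $A$ is central in $V$, and $A$ is clearly free over $\Z/q$. If we restrict the class of $\Gamma$ to $N^q$, evaluate at $1$ and reduce modulo $p$, we obtain the reduction of $z$. So the extension does not split over any subgroup of order $p$ of $N^q$. This means that $\Omega_1(V)\leq A$, which proves condition (1) of Definition~\ref{de:shadow}.

The preimage of $U$ in $\hat\Gamma$ is a central extension of $U$ by $\hat A^q=\Omega_1(\hat A)$. In it, the preimage of $\Omega_1(U)=\Omega_1(A)$ is $\hat A^{q/p}$, a free $\Z/p^2$-module. This proves (3).

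The image of $U^q$ in $G$ is $N^{q^3}$, which contains $[N^{q^2},N^q]$. Therefore $[U,V]\leq AU^q$. Now $AU^q/U^q$ is central in $V/U^q$ and has exponent dividing $q$. So, for $u\in U$, the map $v\mapsto[u,v]$ is a homomorphism $V\to AU^q/U^q$ that is trivial on $V^q$ and on $A$. But $V^qA=U$, and (2) follows.

The cokernel of $\partial$ is $\Gamma/AU^q=G/N^{q^3}$ and its kernel is $A\cap U^q$. The powerful group $U$ is generated by $A$ and $r$ further elements, and the $q$th powers of the latter generate $U^q$. Being powerful, $U^q$ has rank at most $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We have $|G:N^{q^3}|\leq p^mq^{3r}$ and $|A|=q^{r|G:N^q|}$, so the shadow just constructed has bounded size. The second assertion follows from Corollaries~\ref{cor:degree} and~\ref{cor:compare}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:count}]
Take $k=m+2$. It is enough to count the shadows that arise in Proposition~\ref{pr:cover}. Such a shadow is determined by the following data.
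\begin{enumerate}
\item[(a)] The group $\bar G=G/N^{q^3}$ and its normal subgroup $\bar N=N/N^{q^3}$. These determine $A$, which is coinduced from the trivial $\bar N^q$-module $(\Z/q)^r$.
\item[(b)] The submodule $M=\ker\partial$ of $A$.
\item[(c)] The class in $H^2(\bar G;A/M)$ of the extension $\bar\Gamma$.
\end{enumerate}
Indeed, $\partial$ is then the map $A\to A/M\leq\bar\Gamma$ and $\bar U$ is the preimage of $\bar N^{q^2}$. All the implied constants below are absolute.

A group of rank at most $r$ and order $p^n$ is a central extension by $\Z/p$ of one of order $p^{n-1}$. By Theorem~\ref{th:known}(3) and induction, there are at most $p^{nm^2}$ such groups, and each has at most $p^{nr}$ subgroups. For $\bar G$ we have $n\leq m+3kr$, so there are $p^{O(rm^3)}$ choices for (a).

The abelian group $M$ has rank at most $r$ and exponent dividing $q$, which allows at most $(k+1)^r$ isomorphism types. It has at most $q^{r^2}$ endomorphisms and $\bar G$ has $r$ generators, so there are at most $q^{r^3}$ actions. For each of these,
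\[ |\Hom_{\bar G}(M,A)|=|\Hom_{\bar N^q}(M,(\Z/q)^r)|\leq q^{r^2}. \]
So there are $p^{O(r^3m)}$ choices for (b).

Finally, the long exact sequence, Shapiro's Lemma and Theorem~\ref{th:known}(3) give
\[ |H^2(\bar G;A/M)|\leq|H^2(\bar N^q;(\Z/q)^r)|\cdot|H^3(\bar G;M)|\leq q^{rm^2+rm^3}. \]
So there are $p^{O(rm^4)}$ choices for (c). Since $m=O(r\log r)$, the total is $p^{O(r^5\log^4r)}$.
\end{proof}

\section{Further Results}
\label{sec:further}

It remains to prove the lower bound and the statements that involve infinite groups. For the lower bound we use groups of the kind counted by Higman \cite{Hi}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:count}]
Put $b=\lfloor r/3\rfloor$ and $a=r-b$, and let $E=(\Z/p)^a$. The subspace $H^1(E)\cdot H^1(E)$ of $H^2(E)$ has dimension at least $\binom a2$. For each $b$-dimensional subspace $K$ of it, a basis of $K$ defines a central extension $G_K$ of $E$ by $(\Z/p)^b$. This group has order $p^r$, so its rank is at most $r$.

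By the five-term exact sequence, inflation from $E$ to $G_K$ is an isomorphism in degree 1 and has kernel $K$ in degree 2. Hence the graded ring $H^*(G_K)$ determines $K$ up to the action of $\Gl_a(\F)$. The number of orbits is at least $p^n$, where $n=b\bigl(\binom a2-b\bigr)-a^2=\frac2{27}r^3-O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cong}]
Write $G_n=G/V^{p^n}$. For $n\geq2$, the subgroup $\Omega_1(V/V^{p^n})=V^{p^{n-1}}/V^{p^n}$ is central in $V/V^{p^n}$ and its preimage in $V/V^{p^{n+1}}$ is isomorphic to $(\Z/p^2)^d$. So $V/V^{p^n}$ is $\Omega$-extendible, and $H^*(G_n)$ is $2(d+1)f^2$-bounded by Proposition~\ref{pr:degree}.

For any $q$ and any $n$ with $p^n\geq q^2$, set
\[ \Gamma=G/V^{qp^n},\qquad U=V^q/V^{qp^n},\qquad A=V^{p^n}/V^{qp^n}. \]
Identify $V$ with its Lie lattice $\mathfrak v$ \cite[Chapters~4 and~9]{DDMS}. The group law on $V^{p^n}=p^n\mathfrak v$ agrees with addition modulo $qp^n\mathfrak v$, so $A\cong\mathfrak v/q\mathfrak v$ as a $G$-module. The commutator formula of Section~\ref{sec:power} shows that $A$ is central in $U$ and that $U/U^q$ is abelian. By the previous paragraph, $U$ is $\Omega$-extendible and $\Omega_1(U)\leq A$. So we have a $q$-cover of $G_n$. Its shadow is
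\begin{equation}
\label{eq:shadow}
\bar\Gamma=G/V^{q^2},\qquad\bar U=V^q/V^{q^2},\qquad A=\mathfrak v/q\mathfrak v,\qquad\partial\text{ trivial},
\end{equation}
which does not depend on $n$. Let $q$ be the least power of $p$ that is at least $2p(d+1)f^2$, and apply Corollary~\ref{cor:compare}.

For $G=\Gl_a(\Z_p)$, let $V$ be the congruence subgroup of level $p^2$. Then $d=a^2$, $f\leq p^{2a^2}$ and $G_n=\Gl_a(\Z/p^{n+2})$, and we can use $q=p^{5a^2+2}$.
\end{proof}

The cohomology of infinite powerful $\Omega$-extendible groups is also calculated in \cite{MS}. We derive the form that we need from the finite case.

\begin{proof}[Proof of Lemma~\ref{le:structure} for infinite $U$]
Put $U_n=U/U^{p^n}$ and $Z_n=U^{p^{n-1}}/U^{p^n}$, and choose $i$ such that $V=U^{p^i}$ is uniform. No element of the compact set $U\setminus WV$ has trivial $p$th power, so for large $n$ none has its $p$th power in $U^{p^n}$. Since $WV=W\times V$, it follows that $\Omega_1(U_n)=W\times Z_n$ for large $n$. This subgroup is central and lies in $U_n^{q/p}$.

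The $y_j$ are inflated from some $U_{n_0}$. For large $n>n_0$, their inflations to $U_n$ restrict to a basis of the summand $B(W)$ of $B(W\times Z_n)$. The components $y'_j$ of the class of the central extension $U_{n+1}\to U_n$ restrict to a basis of the summand $B(Z_n)$. So $U_n$ is $\Omega$-extendible and the finite case applies. It shows that $U/U^q$ is free and that
\[ H^*(U_n)=\Lambda(H^1(U))\otimes\F[y_j]\otimes\F[y'_j]. \]
Inflation to $U_{n+1}$ preserves $H^1(U)$ and the $y_j$ and kills the $y'_j$. Now pass to the direct limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prop}]
The shadows in Section~\ref{sec:rank} were constructed and counted for all pro-$p$ groups of rank at most $r$. So we only need to extend Corollary~\ref{cor:degree} to an infinite such group $G$.

Let $V$ be a uniform open normal subgroup of $G$ and let $q$ be arbitrary. Taking $\Gamma=G$, $U=V^q$ and $A=1$ gives a $q$-cover of $G$, whose shadow is a retract of \eqref{eq:shadow}. By Theorem~\ref{th:compare}, the truncated algebra $H^{<q}(G)$ is a retract of $H^{<q}(G/V^{p^n})$ for large $n$. The ring $H^*(G/V^{p^n})$ is $L$-bounded for $L=p^{m+1}$, by Corollary~\ref{cor:degree}.

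A connected graded algebra is $L$-bounded if and only if $\Tor_1(\F,\F)$ vanishes in internal degrees at least $L$ and $\Tor_2(\F,\F)$ vanishes in internal degrees at least $2L$. The bar complex shows that, in internal degrees less than $q$, these groups are functors of the truncated algebra. So they vanish as required for $H^*(G)$ in internal degrees less than $q$. Since $q$ is arbitrary, $H^*(G)$ is $L$-bounded.
\end{proof}

\end{document}
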